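\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\numberwithin{prop}{section}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\Press}{Pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}
\title[The essential spectral gap of twisted Laplacians]{The essential spectral gap of twisted Laplacians on typical compact hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

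\begin{abstract}
Gong and Jin conjectured that the Laplacian twisted by a real harmonic 1-form $\omega$ on a compact hyperbolic surface has essential spectral gap at least $\frac12(\Press(2\omega)-1)$. We prove that on a Weil--Petersson random surface the gap equals this number, up to an error which is uniform in $\omega$ and tends to zero as the genus grows. The upper bound extends to all finite-dimensional representations of the fundamental group, and the lower bound to all those with non-negative traces. The main ingredient is that the gradient of length on Teichm\"uller space nearly separates long geodesics, even at a coarse resolution.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}
Let $X=\Gamma\backslash\HH$ be a closed oriented hyperbolic surface of genus $g$ and let $\omega$ be a real harmonic 1-form on $X$. We consider the non-self-adjoint operator
$$\Delta_\omega f=\Delta f-2\langle\omega,df\rangle+|\omega|^2f .$$
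Write the eigenvalues of $-\Delta_\omega$ as $\frac14+r_j^2$ with $\Im r_j\geq0$. The numbers $\frac12\pm ir_j$ are the spectral zeros of the twisted Selberg zeta function. As in Gong--Jin \cite{GJ}, the counting function and the \emph{essential spectral gap} are
\begin{equation}
\label{e:def}
N_A(R):=\#\{j:|\Re r_j|\leq R,\ \Im r_j\geq A\},\qquad
G_\omega:=\limsup_{j\to\infty}\Im r_j .
\end{equation}
Thus $G_\omega=0$ is the asymptotic Riemann hypothesis for that zeta function.

Let $\Press$ be the pressure for the geodesic flow and $\|\omega\|_s$ the stable norm. The bounds proved or recalled in \cite{GJ} are
\begin{gather}
\label{e:known-lb}
G_\omega\geq\max\Big\{2\|\omega\|_s-\Press(\omega)-\tfrac12,\ \ \tfrac12(\Press(2\omega)-1)-\big(2\Press(\omega)-\Press(2\omega)\big)\Big\},\\
\label{e:known-ub}
G_\omega\leq\min\big\{\Press(\omega)-\tfrac12,\ \|\omega\|_s\big\}.
\end{gather}
The right-hand side of \eqref{e:known-lb} equals $-1$ at $\omega=0$, and it is positive only for large forms. Gong and Jin conjectured that
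\begin{equation}
\label{e:conj}
G_\omega\geq\tfrac12(\Press(2\omega)-1).
\end{equation}

We prove \eqref{e:conj} and the opposite inequality, with an arbitrarily small error, for typical surfaces of large genus. Call $X$ \emph{$S$-sparse} if every closed ball of radius $S$ in $\HH$ contains at most $S^2$ points of each $\Gamma$-orbit. For $S\geq1$ this holds if the systole exceeds $2S$. A Weil--Petersson random surface is $\frac1{10}\log g$-sparse with probability tending to one, see Section \ref{s:sparse}. ``Almost every'' refers to the Weil--Petersson measure on the moduli space of a given genus, and $\mathbb P_g$ is this measure normalized to have mass one.

\begin{thm}
\label{t:gap}
For every $\varepsilon>0$ there is $S_0$ such that, for $S\geq S_0$ and in every genus, almost every $S$-sparse surface satisfies
\begin{equation}
\label{e:gap}
\Big|G_\omega-\tfrac12(\Press(2\omega)-1)\Big|\leq\varepsilon\quad\text{for all real harmonic 1-forms }\omega .
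\end{equation}
In particular, the $\mathbb P_g$-probability of \eqref{e:gap} tends to one as $g\to\infty$.
\end{thm}

Note the order of the limits: $G_\omega$ is a high-frequency limit on one fixed surface. The lower bound comes with a count of eigenvalues.

\begin{thm}
\label{t:count}
The surfaces in Theorem \ref{t:gap} can be taken to have the following property as well. For all $\omega$, all $\beta\in(0,1)$ and
$$0<A<\tfrac12(\Press(2\omega)-1)-\frac{\varepsilon}{1-\beta},$$
we have $N_A(R)\geq R^\beta$ for all sufficiently large $R$.
\end{thm}

Both theorems are cases of a statement about flat bundles. For a finite-dimensional complex representation $\rho$ of $\Gamma$, let $\Delta_\rho$ be the Laplacian acting on functions with $\phi(\gamma z)=\rho(\gamma)\phi(z)$. Define $N_A$ and $G_\rho$ as in \eqref{e:def}, and put
$$P_\rho:=\limsup_{L\to\infty}\frac1L\log\sum_{\gamma\in\mathcal G(X),\ \ell_\gamma\leq L}|\tr\rho(\gamma)|^2 ,$$
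where $\mathcal G(X)$ is the set of oriented closed geodesics and $\ell_\gamma$ is the length. For $\rho(\gamma)=e^{\int_\gamma\omega}$, the operators $\Delta_\rho$ and $\Delta_\omega$ have the same spectrum and $P_\rho=\Press(2\omega)$, see \cite[\S2]{GJ}.

\begin{thm}
\label{t:rep}
For every $\varepsilon>0$ there is $S_0$ such that, for $S\geq S_0$, almost every $S$-sparse surface has the following two properties.
\begin{enumerate}
\item Every finite-dimensional representation satisfies $G_\rho\leq\frac12(P_\rho-1)+\varepsilon$.
\item If $\tr\rho(\gamma)\geq0$ for all $\gamma$, $\beta\in(0,1)$ and $0<A<\frac12(P_\rho-1)-\frac{\varepsilon}{1-\beta}$, then $N_A(R)\geq R^\beta$ for large $R$. In particular $G_\rho\geq\frac12(P_\rho-1)-\varepsilon$ for such $\rho$.
\end{enumerate}
\end{thm}

Gong and Jin showed that quantum unique ergodicity fails for $\Delta_\omega$ if $\|\omega\|_s>\frac32$. On typical surfaces we obtain this for forms of arbitrarily small mean size.

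\begin{cor}
\label{c:nonque}
Fix $c>0$. With $\mathbb P_g$-probability tending to one, both the asymptotic Riemann hypothesis and quantum unique ergodicity fail for every real harmonic $\omega$ with $\int_X|\omega|^2\geq c\Vol(X)$.
\end{cor}

We do not remove the error $\varepsilon$ on a fixed surface, so the exact inequality \eqref{e:conj} is not proved here. See Section \ref{s:nonque}.

\subsection{Outline of the proof}
The trace formula at frequency $T$ and time $L$ involves a sum of terms $e^{\int_\gamma\omega-\ell_\gamma/2}e^{iT\ell_\gamma}$ with $\ell_\gamma\approx L$. If the phases behave like independent ones, the sum has size $e^{\frac12(\Press(2\omega)-1)L}$. Passing from the sum to individual eigenvalues costs a power of $T$, so we need $T\leq e^{\varepsilon L}$. An average over $T$, as in \cite{JN,GJ}, is then much too short to isolate the diagonal.

We average instead over a small cube in Teichm\"uller space. This removes the pairs of geodesics whose length functions have gradients more than $e^{-\eta L}$ apart, where $\eta$ is a small multiple of $\varepsilon$. Theorem \ref{t:sep} shows that the remaining pairs weigh at most $e^{\eta L}$ times as much as the diagonal. To prove it we cut the geodesics into boundedly many blocks and estimate the matrices coupling consecutive blocks. The moments of these matrices count approximate linear relations between geodesic rays. On a sparse surface, a deformation concentrated near one ray shows that the rays in such a relation must accompany one another.

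\subsection{Related works}
Sj\"ostrand \cite{Sj} and Anantharaman \cite{An} gave upper bounds for $N_A(R)$. For arithmetic surfaces Anantharaman also proved $G_\omega\geq\Press(\omega)-\frac54$. Naud--Spilioti \cite{NS} treat general representations, and Gong \cite{Go} studies the distribution of the eigenvalues of $\Delta_\omega$ in large genus.

Conjecture \eqref{e:conj} is modelled on the conjecture of Jakobson--Naud \cite{JN} for convex co-compact surfaces; see \cite{CD,So} for recent upper bounds in that setting. Half the pressure of the doubled potential also governs the gap of random covers at bounded frequency, see Moy \cite{Mo1}. Random parameters have been used to justify a diagonal approximation by Naud \cite{Na} for circle extensions, by Ingremeau--Vogel \cite{IV} and Moy \cite{Mo2} for perturbations which depend on the frequency, and by Rudnick \cite{Ru} when the genus tends to infinity first. In our setting there are only $6g-6$ parameters, while the frequency tends to infinity.

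The positivity argument in Section \ref{s:lower} goes back to \cite{JN}. Lemma \ref{l:ihara} is a block version of an inequality of Benaych-Georges--Bordenave--Knowles \cite{BBK}; Ihara--Bass formulas with operator coefficients appear in Bordenave--Collins \cite{BC}. We iterate the lemma in the manner of the broad--narrow analysis of Bourgain--Guth \cite{BG}.

\subsection{Organization of the paper}
Section \ref{s:prelims} collects facts on the trace formula, sparse surfaces and the variation of length. Section \ref{s:sep} proves the separation theorem. Section \ref{s:proof} deduces Theorem \ref{t:rep}, and with it Theorems \ref{t:gap} and \ref{t:count}. Section \ref{s:nonque} proves Corollary \ref{c:nonque} and discusses what remains open.

\subsection*{Notation}
We fix $o\in\HH$. The letter $C_0$ stands for absolute constants. The constants $C$, and those implied by $O(\cdot)$ and $\asymp$, may depend on all fixed data, including $X$ and $\rho$, but not on the large parameters $L,\tau,T$. Both kinds may change from line to line. On $\RR^D$ we use the supremum norm, and $\fint$ denotes an average.

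\section{Preliminaries}
\label{s:prelims}

\subsection{The twisted Laplacian and the trace formula}
We use the following facts, see M\"uller \cite{Mu} and Naud--Spilioti \cite{NS}. The spectrum of $\Delta_\rho$ is discrete, $\Im r_j$ is bounded, and $N_0(R)=O(R^2)$. For even $f\in C_c^\infty(\RR)$ and $\hat f(r)=\int e^{-irt}f(t)\,dt$,
\begin{equation}
\label{e:trace}
\sum_j\hat f(r_j)=\frac{\dim\rho\,\Vol(X)}{4\pi}\int_\RR r\hat f(r)\tanh(\pi r)\,dr
+\sum_{\gamma\in\mathcal G(X)}\frac{\ell_\gamma^\#\tr\rho(\gamma)f(\ell_\gamma)}{2\sinh(\ell_\gamma/2)},
\end{equation}
where $\ell_\gamma^\#$ is the primitive length. Neither the spectrum nor $P_\rho$ changes if $\rho$ is replaced by the sum of its composition factors. \emph{From now on $\rho$ is semisimple.}

We also use Selberg's transform. If $\Delta\phi+(\frac14+r^2)\phi=0$ on $\HH$, then
\begin{equation}
\label{e:selberg}
\int_\HH\kappa(d(x,y))\phi(y)\,dy=\hat f(r)\phi(x),\qquad
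\kappa(d)=-\frac1{\sqrt2\pi}\int_d^\infty\frac{f'(t)\,dt}{\sqrt{\cosh t-\cosh d}} .
\end{equation}
Fix $\psi\in C_c^\infty((-1,1))$ with $\psi\geq0$ and $\psi=1$ on $[-\frac12,\frac12]$. Our test function will always be
\begin{equation}
\label{e:test}
\begin{gathered}
f(t)=\psi(|t|-L)e^{iT|t|},\\
\hat f(r)=e^{-iL(r-T)}\hat\psi(r-T)+e^{iL(r+T)}\hat\psi(-r-T).
\end{gathered}
\end{equation}

\begin{lem}
\label{l:growth}
We have $P_\rho\geq1$ and $\Sigma(L):=\sum_{d(o,\gamma o)\leq L}\|\rho(\gamma)\|^2=e^{(P_\rho+o(1))L}$. There is an increasing sequence of integers $L$, with ratios of consecutive terms tending to one, along which
\begin{equation}
\label{e:diag}
\sum_{\gamma\in\mathcal G(X),\ |\ell_\gamma-L|\leq1/2}|\tr\rho(\gamma)|^2\geq e^{(P_\rho-o(1))L}.
\end{equation}
\end{lem}
\begin{proof}
Since $\Sigma(L+L')\leq\Sigma(L+C)\Sigma(L'+C)$, the limit $P=\lim L^{-1}\log\Sigma(L)$ exists. It is at least 1 because $\|\rho(\gamma)\|\|\rho(\gamma^{-1})\|\geq1$. Choosing representatives with axes near $o$ gives $P_\rho\leq P$.

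The trace form is nondegenerate on the semisimple algebra spanned by $\rho(\Gamma)$. Hence $\|\rho(\gamma)\|\leq C\max_{\gamma'}|\tr\rho(\gamma\gamma')|$, with $\gamma'$ in a fixed finite set. A conjugacy class of length $\ell$ has at most $C\ell e^{(L-\ell)/2}$ elements with $d(o,\gamma o)\leq L$, since their axes pass within $\frac12(L-\ell)+C$ of $o$. Therefore
$$\Sigma(L)\leq C+CL\sum_{\ell_\gamma\leq L+C}e^{(L-\ell_\gamma)/2}|\tr\rho(\gamma)|^2 .$$
As $P>\frac12$, for each $c>0$ the terms with $\ell_\gamma\leq(1-c)L$ are exponentially smaller than $\Sigma(L)$. So some interval of unit length, centered at an integer $L+o(L)$, contributes $e^{(P-o(1))L}$. This proves $P_\rho=P$ and \eqref{e:diag}.
\end{proof}

\subsection{Sparse surfaces}
\label{s:sparse}
Let $X$ be $S$-sparse with $S\geq1$. Its systole is at least $1/S$. Covering a ball by unit balls gives $\#\{\gamma:d(z,\gamma z')\leq t\}\leq C_0S^2e^t$, and hence
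\begin{equation}
\label{e:tail}
\sum_{\gamma:\ d(z,\gamma z')\geq t}e^{-2d(z,\gamma z')}\leq C_0S^2e^{-t},\qquad z,z'\in\HH,\ t\geq0 .
\end{equation}

Now put $S=\frac1{10}\log g$. By Mirzakhani \cite[Theorem 4.2]{Mi}, the systole is at least $5/S$ with $\mathbb P_g$-probability $1-O(S^{-2})$. By Monk--Thomas \cite{MT}, $X$ is $5S$-tangle-free with probability tending to one, and then for each $z$ the elements with $d(z,\gamma z)\leq2S$ lie in one cyclic group. When both events occur, a ball of radius $S$ contains at most $1+\frac45S^2$ points of an orbit. So $X$ is $S$-sparse with probability tending to one.

\subsection{Deformations and the variation of length}
\label{s:deform}
View $\HH$ as the upper sheet of $\{\langle z,z\rangle=-1\}$ in $V=\RR^{2,1}$. Define the cross product by $\langle v\times v',v''\rangle=\det(v,v',v'')$. Each $z\in\HH$ gives a Euclidean norm
$$|v|_z^2=\langle v,v\rangle+2\langle v,z\rangle^2,\qquad |\langle v,v'\rangle|\leq|v|_z|v'|_z .$$
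Along a unit speed geodesic, $|v|_{z(t)}^2$ is a combination of $e^{2t},1,e^{-2t}$ with non-negative coefficients. So it is convex, and $|v|_{z'}\leq e^{d(z,z')}|v|_z$. A nonzero null vector $v$ determines a boundary point $[v]$, and $|v|_{z(t)}=e^{-t}|v|_{z(0)}$ along every ray to $[v]$. The vector
$$n(x,y)=\frac{x\times y}{\sinh d(x,y)}=-n(y,x)$$
is the unit normal to the geodesic $[x,y]$ at each of its points.

Let $D=6g-6$. A small chart of Teichm\"uller space is given by a real-analytic family of Fuchsian representations $\pi_u$, where $u$ lies in a bounded open set $U\subset\RR^D$. We write $\nabla$ for the gradient in $u$. At a given $u$ we identify $\Gamma$ with $\pi_u(\Gamma)$. Then $\partial_i\pi_u(\gamma)v=c_i(\gamma)\times\gamma v$, where the cocycles $c_1,\dots,c_D$ form a basis of $H^1(\Gamma,V)$ (Weil \cite{We}). Differentiating $\cosh d=-\langle x,\pi_u(\gamma)y\rangle$ gives
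\begin{equation}
\label{e:firstvar}
\partial_i\,d(x,\pi_u(\gamma)y)=\langle c_i(\gamma),n(x,\gamma y)\rangle .
\end{equation}
If $x=y$ lies on the axis of $\gamma$, this equals $\partial_i\ell_\gamma$, as in Goldman--Margulis \cite{GM}.

\begin{lem}
\label{l:deriv}
For $x,y$ in a fixed ball and $d(o,\gamma o)$ large, locally uniformly in $u$,
$$|\partial_u^\alpha d(x,\pi_u(\gamma)y)|+|\partial_u^\alpha\ell_\gamma|\leq C_\alpha\,d(o,\gamma o).$$
\end{lem}
\begin{proof}
For $u$ in a small complex ball, the representations $\pi_u$ are uniformly quasi-Fuchsian, with limit sets close to the real circle. So $\pi_u(\gamma)$ is loxodromic. For long $\gamma$, the matrix $\pi_u(\gamma)/\|\pi_u(\gamma)\|$ is close, up to a phase, to a map $v\langle\cdot,v'\rangle$ with $v,v'$ real null vectors of size $\asymp1$. A null vector is never orthogonal to a point of $\HH$, so $|\langle x,\pi_u(\gamma)y\rangle|\asymp\|\pi_u(\gamma)\|$ is large. Thus both functions extend holomorphically to a fixed ball, with real part between $0$ and $Cd(o,\gamma o)$. Apply the Borel--Carath\'eodory and Cauchy inequalities.
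\end{proof}

A \emph{deformation} is a $C^1$ map $s:\HH\to V$ such that $s(\gamma z)=\gamma s(z)+c(\gamma)$ for some cocycle $c$. Equivalently, $ds$ is $\Gamma$-equivariant. Put $\|s\|=\sup_z|ds|_z$. This is a norm on the space $\mathcal S$ of deformations modulo constants. Using a partition of unity, choose deformations $s_i$ with cocycles $c_i$. Every deformation can be written as
\begin{equation}
\label{e:decomp}
s=\sum_i a_is_i+s'+v,\qquad s'(\gamma z)=\gamma s'(z),\qquad |a|+\sup_z|s'(z)|_z\leq C\|s\|,
\end{equation}
with $v\in V$ constant. Indeed, if $s(o)=0$, then the cocycle of $s$ is $O(\|s\|)$ on generators. It is therefore the sum of $\sum a_ic_i$ and a coboundary, both of size $O(\|s\|)$, and $s'$ is $O(\|s\|)$ on a fundamental domain.

Define the symmetric, $\Gamma$-invariant function
$$\Phi(x,y)=\big(\langle s_i(y)-s_i(x),n(x,y)\rangle\big)_{1\leq i\leq D}\in\RR^D .$$

\begin{lem}
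\label{l:four}
If $d(x,x')\leq1$ and $d(x,y)\geq2$, then $|\Phi(x,y)-\Phi(x',y)|\leq Cd(x,x')$. If $z,z'$ lie within bounded distance of $[x,y]$, in this order, and $d(z,z')=\tau+O(1)$ is large, then
$$\Phi(x,y)-\Phi(x,z')-\Phi(z,y)+\Phi(z,z')=O(\tau e^{-\tau}).$$
\end{lem}
\begin{proof}
Write $s$ for one of the $s_i$. The first difference is
$$\langle s(y)-s(x'),v\rangle+\langle s(x')-s(x),n(x,y)\rangle,\qquad v=n(x,y)-n(x',y).$$
Here $|v|_y$ is at most the angle at $y$, which is $O(e^{-d(x,y)}d(x,x'))$. Integrating $\langle ds,v\rangle$ along $[y,x']$ gives the first claim.

Put $v_x=n(x,y)-n(x,z')$, $v_y=n(x,y)-n(z,y)$ and $v=v_x-n(z,y)+n(z,z')$. The second expression equals
$$\langle s(z)-s(x),v_x\rangle+\langle s(z')-s(z),v\rangle+\langle s(y)-s(z'),v_y\rangle .$$
We have $|v_x|_x\leq Ce^{-d(x,z')}$. So at the point of $[x,z]$ at distance $t$ from $z$, the norm of $v_x$ is $O(e^{-\tau-t})$, and the first term is $O(e^{-\tau})$. The angle at $z$ between $y$ and $z'$ is $O(e^{-\tau})$, so $|v|_z=O(e^{-\tau})$. By symmetry, the third term and $|v|_{z'}$ are $O(e^{-\tau})$. By convexity, $v$ has norm $O(e^{-\tau})$ along all of $[z,z']$, which bounds the middle term.
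\end{proof}

\section{Separation of geodesics}
\label{s:sep}

\subsection{Statement}
Let $\Theta(p)=\prod_i(1-|p_i|)_+$ for $p\in\RR^D$. For $\delta>0$, let $\EE_\delta$ be the expectation over the random vector $\xi\in\RR^D$ with $\EE_\delta e^{i\xi\cdot p}=\Theta(p/\delta)$; its density is a product of Fej\'er kernels. For a finite positive measure $\nu$ on $\RR^D$ put
$$\|\nu\|_\delta^4:=\EE_\delta|\hat\nu(\xi)|^4=\int\Theta\Big(\frac{p_1-p_2-p_3+p_4}\delta\Big)\,d\nu^{\otimes4}.$$
The quantity $\|\nu\|_\delta$ is subadditive and translation invariant, and it increases with $\nu$ and with $\delta$. By the Cauchy--Schwarz inequality, for real $\lambda$ with $|\lambda|\geq1$,
\begin{align}
\label{e:pairs}
\nu^{\otimes2}\{|p_1-p_2|\leq\delta/2\}&\leq2^D\|\nu\|_\delta^2,\\
\label{e:quads}
\nu^{\otimes4}\{|p_1-p_2-\lambda(p_3-p_4)|\leq\delta/2\}&\leq2^D\|\nu\|_\delta^2\|\nu\|_{\delta/|\lambda|}^2\leq2^D\|\nu\|_\delta^4 .
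\end{align}

\begin{thm}
\label{t:sep}
For every $\eta>0$ there is $S_0$ with the following property. Let $X$ be $S$-sparse with $S\geq S_0$, and fix $\rho$ and $C_1>0$. For each $\gamma\in\Gamma$ with $|d(o,\gamma o)-L|\leq C_1$, choose points $x_\gamma,y_\gamma$ within distance $C_1$ of $o$. Place the mass $\|\rho(\gamma)\|$ at $\nabla d(x_\gamma,\pi_u(\gamma)y_\gamma)\in\RR^D$, the gradient being taken at $X$. The resulting measure $\nu$ satisfies
$$\|\nu\|_{e^{-\eta L}}^2\leq Ce^{(P_\rho+\eta)L},$$
with $C$ independent of $L$ and of the chosen points.
\end{thm}

This holds on every sparse surface. The diagonal terms show that $P_\rho$ cannot be replaced by a smaller number.

\subsection{Linear relations between rays}
For $z\in\HH$ and a null vector $v$, define $\Psi(z,v)\in\mathcal S^*$ by integrating along the ray from $z$ to $[v]$:
$$\Psi(z,v)(s)=\int_z^{[v]}\langle ds,v\rangle .$$
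Since the norm of $v$ decays like $e^{-t}$ along this ray,
\begin{equation}
\label{e:psi}
\|\Psi(z,v)\|\leq|v|_z,\qquad \big(\Psi(z,v)-\Psi(z',v)\big)(s)=\langle s(z')-s(z),v\rangle .
\end{equation}

\begin{lem}
\label{l:ray}
Let $X$ be $S$-sparse with $S$ large in terms of $N$, and put $m=S/10$. Take at most $N+1$ points $z_0,z_1,\dots$ and null vectors $v_0,v_1,\dots$ with
$$|v_0|_{z_0}=1,\qquad|v_j|_{z_j}\leq N,\qquad\Big\|\sum_j\Psi(z_j,v_j)\Big\|\leq e^{-2m}.$$
Let $\sigma_j$ be the unit speed ray from $z_j$ to $[v_j]$. Then $\sigma_0(m)$ lies within $C_0\log S$ of either
\begin{itemize}
\item[(a)] one of at most $3S^2$ geodesics which depend only on $z_0$, or
\item[(b)] $[z_0,\gamma z_j]\cup\gamma\sigma_j([0,m])$, for some $j\geq1$ and $\gamma\in\Gamma$ with $d(z_0,\gamma z_j)\leq S$.
\end{itemize}
\end{lem}
\begin{proof}
We construct a test deformation. Identify $V$ with the real polynomials $p(\zeta)$ of degree at most two, with $\langle p,q\rangle=p'q'-pq''-p''q$. The point $x+iy$ of the upper half-plane corresponds to $((\zeta-x)^2+y^2)/2y$, and
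$$|p|_{x+iy}^2=2y^{-2}p(x)^2+p'(x)^2+\tfrac12y^2(p'')^2 .$$
Choose the identification so that $z_0=i$ and $v_0=\pm\zeta^2/\sqrt2$. Then $\sigma_0(m)=ia$ with $a=e^{-m}$. Take $\chi\in C_c^\infty((-1,1))$ equal to 1 near 0, put $\chi_a(x)=a\chi(x/a)$, and set
$$s_0(x+iy)=\chi(y/a)\sum_{j=0}^2\frac{\chi_a^{(j)}(x)}{j!}(\zeta-x)^j .$$
Then $\partial_xs_0=\frac12\chi(y/a)\chi_a'''(x)(\zeta-x)^2$, while $y\partial_ys_0$ has bounded norm and is supported where $y$ is comparable to $a$. So $ds_0$ vanishes outside the box $\{|x|\leq a,\ y\leq a\}$, and in the box
$$|ds_0|_z\leq C_0(y/a)^2\leq C_0e^{-2d(z,ia)} .$$
By \eqref{e:tail}, the sum of the $\Gamma$-translates of $ds_0$ converges locally uniformly. It is the differential of a deformation $s$ with $\|s\|\leq C_0S^2$. The hypothesis gives
\begin{equation}
\label{e:tested}
\Big|\sum_j\sum_{\gamma\in\Gamma}\int_{\gamma\sigma_j}\langle ds_0,\gamma v_j\rangle\Big|\leq C_0S^2e^{-2m}.
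\end{equation}

The term $(j,\gamma)=(0,1)$ has absolute value $\sqrt2e^{-m}$. By \eqref{e:tail}, the parts of the rays with $t\geq m+3\log S$ contribute at most $C_0N^2S^{-1}e^{-m}$ in total. The parts at distance at least $2m$ from $ia$ contribute at most $C_0N^2S^2e^{-2m}$. For large $S$, \eqref{e:tested} therefore gives $(j,\gamma)\neq(0,1)$ and $t\leq m+3\log S$ such that $\gamma\sigma_j(t)$ lies in the box and within $2m$ of $ia$. In particular $d(z_0,\gamma z_j)\leq S$. The segment from $z_0$ to any point of the box passes within $C_0$ of $ia$. As triangles are thin, $ia$ is within $C_0\log S$ of $[z_0,\gamma z_j]\cup\gamma\sigma_j([0,m])$. If $j\geq1$ this is (b).

Suppose $j=0$. There are at most $S^2$ possibilities for $\gamma\neq1$. Let $\alpha$ be the axis of $\gamma$ and $z'$ the projection of $z_0$ on it. We claim that $\sigma_0(m)$ is within $C_0\log S$ of $[z_0,\gamma z_0]\cup\alpha\cup\gamma[z_0,z']$, which gives (a). We may assume that $\sigma_0(m)$ is joined to some $\gamma\sigma_0(t)$, $t\leq m$, by a segment of length at most $C_0\log S$ which stays at distance at least $2\log S$ from $\alpha$. At distance $d$ from $\alpha$, the projection to $\alpha$ contracts by the factor $1/\cosh d$. So this segment projects to length at most $1/(2S)$. Since $\ell_\gamma\geq1/S$, the projections of $\sigma_0(t)$ and $\sigma_0(m)$ are at least $1/(2S)$ apart. Hence $\cosh d(\sigma_0(t'),\alpha)\leq2S^2$ for some $t'\in[t,m]$. Then $\sigma_0(t)\in[z_0,\sigma_0(t')]$ lies within $C_0\log S$ of $[z_0,z']\cup\alpha$. Applying $\gamma$ proves the claim.
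\end{proof}

Identify $\partial\HH$ with the circle of directions at $o$. For $t\geq0$, let $\mathcal D_t$ be its dyadic partition into $2^{\lfloor t/\log2\rfloor}$ equal arcs. For $I\in\mathcal D_t$, let $z(I)$ be the point at distance $t$ from $o$ in the direction of the midpoint of $I$. If $[v]\in I$, then $|v|_{z(I)}$ and $e^{-t}|v|_o$ agree up to a factor $C_0$. If $[v]\in I'\subset I$ with $I'\in\mathcal D_{t+m}$, then the point at distance $m$ from $z(I)$ towards $[v]$ is within $C_0$ of $z(I')$.

\begin{prop}
\label{p:decode}
Let $X$ be $S$-sparse with $S$ large in terms of $N$. Let $W\subset\mathcal S^*$ be a subspace of dimension at most 6, let $t_1,\dots,t_N\in[0,\tau]$, and let $\mathcal E_i\subset\mathcal D_{t_i}$. Call $(I_i)\in\prod\mathcal E_i$ a \emph{solution} if there are null vectors $v_i$ with
$$[v_i]\in I_i,\qquad e^{t_i}\leq|v_i|_o\leq e^{t_i+1},\qquad\dist\Big(\sum_i\Psi(o,v_i),W\Big)\leq1 .$$
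The number of solutions is at most $C_{N,S}\,e^{\tau}\prod_i|\mathcal E_i|^{1/2}$.
\end{prop}
\begin{proof}
Fix the vectors $v_i$ for each solution. Let $m=S/10$, and let $I_i^j$ be the arc of $\mathcal D_{\max(t_i-jm,0)}$ containing $I_i$. Let $\mu_i(I)$ be the proportion of the arcs of $\mathcal E_i$ contained in $I$. Put
$$\Sigma_j=\sum\prod_i\mu_i(I_i^j)^{1/2},$$
where the sum is over the distinct tuples $(I_i^j)_i$ which come from solutions. Then $\Sigma_j\leq1$ for $j\geq\tau/m$, and we must show $\Sigma_0\leq C_{N,S}e^\tau$.

We always have $\Sigma_{j-1}\leq(2e^m)^N\Sigma_j$. Call $j$ \emph{regular} if $j\geq3$ and no $t_i$ lies in $[(j-3)m,jm)$. All but $3N+3$ values of $j$ are regular. It suffices to prove
\begin{equation}
\label{e:step}
\Sigma_{j-1}\leq S^{C_0N}\Sigma_j\qquad\text{for regular }j,
\end{equation}
because $S^{C_0N}\leq e^m$ for large $S$.

Fix a regular $j$, and consider the solutions with a given tuple $(I_i^j)_i$. Call $i$ \emph{active} if $t_i\geq jm$. For the other indices, $I_i^{j-1}$ is the whole circle. For active $i$ put $z_i=z(I_i^j)$ and $v_i'=e^{-jm}v_i$, so that $C_0^{-1}\leq|v_i'|_{z_i}\leq C_0$. Let $W'$ be spanned by $W$ and the functionals $s\mapsto\langle s(z_i)-s(o),v\rangle$, $v\in V$. This space does not depend on the solution, and $\dim W'\leq3N+6$. By \eqref{e:psi} and regularity,
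$$\dist\Big(\sum_{i\text{ active}}\Psi(z_i,v_i'),\,W'\Big)\leq4Ne^{-3m}.$$

For each solution choose a nearest point in $W'$. Among these finitely many points, choose a basis of their span with maximal volume. By Cramer's rule, all the points have coordinates in $[-1,1]$ in this basis. Call the rays from $z_i$ to $[v_i']$ of the solutions giving the basis the \emph{reference rays}. Then, for each solution, $\sum\Psi(z_i,v_i')$ is within $C_Ne^{-3m}$ of a combination of the functionals of the reference rays, with coefficients in $[-1,1]$.

Apply Lemma \ref{l:ray} to this relation, with $C_0N^2$ in place of $N$, and with each active $i$ in turn as the index 0. We find that $z(I_i^{j-1})$ is within $C_0\log S$ of one of $C_NS^2$ geodesics. In case (a), and in case (b) with a reference ray, these geodesics do not depend on the solution. In the remaining case they can be chosen to depend only on $I_{i'}^{j-1}$, for one active $i'\neq i$. At most $S^{C_0}$ subarcs $I$ of $I_i^j$ of this generation have $z(I)$ within $C_0\log S$ of a given geodesic, since all these points lie within $m+C_0$ of $z_i$.

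So the tuples $(I_i^{j-1})_i$ are covered by $S^{C_0N}$ families of the following kind. For each active $i$, either $I_i^{j-1}$ is prescribed, or it is a prescribed function of $I_{i'}^{j-1}$ for a prescribed active $i'\neq i$. In the second case draw an arrow $i\to i'$. We claim that over one family
$$\sum\prod_ip_i^{1/2}\leq1,\qquad p_i=\mu_i(I_i^{j-1})/\mu_i(I_i^j).$$
The sum factors over the connected components of the graph of arrows. If a component has a vertex with no outgoing arrow, all its arcs are determined, and its factor is at most 1. Otherwise the component contains a cycle through two distinct vertices $i,i'$. Either of $I_i^{j-1}$ and $I_{i'}^{j-1}$ determines all arcs of the component. Its factor is then at most $\sum(p_ip_{i'})^{1/2}\leq1$, by the Cauchy--Schwarz inequality. This proves \eqref{e:step}.
\end{proof}

\subsection{The matrix coupling two blocks}
We write $\sr$ for the spectral radius.

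\begin{lem}
\label{l:ihara}
Let $H=(H_{ij})$ be a self-adjoint block matrix on a finite-dimensional space $\bigoplus_i\mathcal H_i$, supported on the edges of a simple graph. Consider families $f_{ij}\in\mathcal H_j$ indexed by oriented edges, and put
$$(Bf)_{ij}=\sum_{i'\neq i}H_{ji'}f_{ji'},\qquad\sigma^2=\max_i\Big\|\sum_jH_{ij}H_{ji}\Big\| .$$
Then $\|H\|\leq3\max(\sr(B),\sigma)$.
\end{lem}
\begin{proof}
By scaling, it suffices to show $\|H\|\leq\frac32$ when $\sr(B)<1$ and $\sigma\leq\frac12$. For $t\in[-1,1]$ and $\phi=(\phi_i)$ put
$$f_{ij}=(1-t^2H_{ji}H_{ij})^{-1}(\phi_j-tH_{ji}\phi_i),\qquad(Y_t\phi)_i=\phi_i-t\sum_jH_{ij}f_{ij}.$$
The operator $Y_t$ is self-adjoint, and $f_{ij}+tH_{ji}f_{ji}=\phi_j$. If $Y_t\phi=0$, then $f=tBf$, so $f=0$ and $\phi=0$. Since $Y_0=1$, we get $Y_{\pm1}>0$.

The diagonal part of $Y_t-1+tH$ has norm at most $\frac43\sigma^2$. Its off-diagonal blocks are $-t^3H_{ij}(1-t^2H_{ji}H_{ij})^{-1}H_{ji}H_{ij}$. Their quadratic form is bounded by
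$$\tfrac43\sigma\sum_{i,j}\|H_{ij}\phi_j\|\,\|H_{ji}\phi_i\|\leq\tfrac43\sigma^3\|\phi\|^2 .$$
Thus $\|Y_t-1+tH\|\leq\frac12$, and $\pm H\leq\frac32$.
\end{proof}

We say that a point of $\HH$ lies in an arc if its direction from $o$ does.

\begin{prop}
\label{p:matrix}
Fix integers $b,k\geq2$ and $C_1>0$. Let $X$ be $S$-sparse with $S$ large in terms of $k$. Let $l$ be large, $\tau=bl$ and $\delta=\tau^2e^{-\tau}$. Let $\mathcal X,\mathcal Y\subset\Gamma o$ consist of points $p$ with $|d(o,p)-\tau|\leq C_1$, and assume that any $x\in\mathcal X$ and $y\in\mathcal Y$ subtend an angle at least $1/C_1$ at $o$.

Let $h\in[0,2]$ and $E\geq0$. Assume that, for $0\leq i\leq i'\leq b$, each arc of $\mathcal D_{il}$ contains at most $e^{h(i'-i)l+E}$ arcs of $\mathcal D_{i'l}$ which meet $\mathcal X$, and likewise for $\mathcal Y$. Then the matrix $K=(e^{i\xi\cdot\Phi(x,y)})_{x\in\mathcal X,y\in\mathcal Y}$ satisfies
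$$\big(\EE_\delta\|K\|^{2k}\big)^{1/2k}\leq C\exp\Big(\frac{h\tau}2+2l+2E+\frac{3\tau}k\Big).$$
\end{prop}
\begin{proof}
\emph{Step 1: reduction to non-backtracking operators.}
For $1\leq i\leq b$, color the arcs of $\mathcal D_{il}$ alternately with two colors. Splitting $\mathcal X$ and $\mathcal Y$ into $2^b$ classes each, we may assume that two points of the same set in different arcs of $\mathcal D_{il}$ subtend an angle at least $e^{-il}$. Note also that an arc of $\mathcal D_\tau$ contains $O(1)$ points of $\mathcal X\cup\mathcal Y$.

For $I\in\mathcal D_{il}$ and $J\in\mathcal D_{i'l}$, let $K_{IJ}$ be the corresponding submatrix. If $i+i'=b-1$, the Hilbert--Schmidt norm gives
$$\|K_{IJ}\|\leq Ce^{h(b+1)l/2+E},$$
which is acceptable. If $i+i'\leq b-2$, divide $I$ and $J$ into arcs $I'\in\mathcal D_{(i+1)l}$ and $J'\in\mathcal D_{(i'+1)l}$. Apply Lemma \ref{l:ihara} to $H=\left(\begin{smallmatrix}0&K_{IJ}\\K_{IJ}^*&0\end{smallmatrix}\right)$, on the complete bipartite graph with vertices $I',J'$. This gives
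$$\|K_{IJ}\|\leq3\max\Big(\sr(B_{IJ}),\ \max_{I'}\|K_{I'J}\|,\ \max_{J'}\|K_{IJ'}\|\Big).$$
We iterate at most $b$ times, and there are $O(e^\tau)$ pairs $I,J$ in all. So it suffices to prove, for $i+i'\leq b-2$,
\begin{equation}
\label{e:broad}
\EE_\delta\,\sr(B_{IJ})^{2k}\leq Ce^{5\tau}e^{k(h\tau+4l+3E)} .
\end{equation}

\emph{Step 2: closed walks.}
Use $\sr(B)^{2k}\leq\|B^k\|_{HS}^2$ and expand. The left-hand side of \eqref{e:broad} is at most $Ce^l$ times the number of sequences $(p_j)_{j\in\mathbb Z/2k}$ with the following three properties. They alternate between $\mathcal X\cap I$ and $\mathcal Y\cap J$. For $j\neq0,k$, the points $p_{j-1}$ and $p_{j+1}$ lie in different subarcs. Finally,
\begin{equation}
\label{e:cycle}
\Big|\sum_j(-1)^j\Phi(p_j,p_{j+1})\Big|\leq\delta .
\end{equation}
Put $v_j=(-1)^j\big(n(p_j,p_{j-1})-n(p_j,p_{j+1})\big)$. Then $\sum v_j=0$, and \eqref{e:cycle} says that $|\sum_j\langle s(p_j),v_j\rangle|\leq\delta$ for $s=s_1,\dots,s_D$. The directions from $p_j$ to $p_{j\pm1}$ are within $O(e^{-\tau})$ of the direction to $o$, so $|v_j|_{p_j}=O(e^{-\tau})$. By \eqref{e:decomp},
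\begin{equation}
\label{e:alls}
\Big|\sum_j\langle s(p_j)-s(o),v_j\rangle\Big|\leq C\delta\|s\|\qquad\text{for every deformation }s.
\end{equation}

\emph{Step 3: passage to rays.}
Let $j\neq0,k$, and say $p_j\in\mathcal X$. The angle $\alpha$ between $p_{j-1}$ and $p_{j+1}$ at $o$ satisfies $e^{-(i'+1)l}\leq\alpha\leq Ce^{-i'l}$. In particular $e^\tau\alpha\geq e^l$ is large. The law of cosines at $o$ and at $p_j$ shows that the angle between these points at $p_j$ is $\asymp e^{-\tau}\alpha$. The vector $v_j$ is tangent at $p_j$ to the bisector of this angle, and has length $\asymp e^{-\tau}\alpha$. The bisector passes within bounded distance of $o$.

Write $v_j=v_j^++v_j^-$, where $v_j^\pm$ are null vectors at the two ends of the bisector, and $[v_j^+]$ is the end beyond $p_j$ as seen from $o$. Then $|v_j^\pm|_{p_j}\asymp e^{-\tau}\alpha$ and $|v_j^+|_o\asymp\alpha$. The point $[v_j^+]$ is within $O(e^{-\tau})$ of the direction of $p_j$. The norm of $v_j^-$ decays exponentially along $[p_j,o]$. With \eqref{e:psi} we obtain
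$$\langle s(p_j)-s(o),v_j\rangle=\Psi(o,v_j^+)(s)+O(e^{-\tau}\|s\|).$$
The same holds for $p_j\in\mathcal Y$, with $i$ in place of $i'$.

\emph{Step 4: counting.}
Fix $p_0$ and $p_k$, in $O(e^{2\tau})$ ways. Let $W$ be spanned by the functionals $\langle s(p)-s(o),v\rangle$ with $p\in\{p_0,p_k\}$ and $v\in V$. By \eqref{e:alls}, for a suitable $C$ the vectors $\tilde v_j=v_j^+/(C\delta)$ satisfy
$$\dist\Big(\sum_{j\neq0,k}\Psi(o,\tilde v_j),W\Big)\leq1 .$$
Fix also the integers $t_j=\lfloor\log|\tilde v_j|_o\rfloor$, in $O(\tau^{2k})$ ways. For $p_j\in\mathcal X$ we have
$$0\leq(b-i'-1)l-3\log\tau\leq t_j\leq(b-i')l-\log\tau .$$
Let $\mathcal E_j$ consist of the arcs of $\mathcal D_{t_j}$ which meet $\mathcal X\cap I$, together with their neighbors. Then $[v_j^+]$ lies in an arc of $\mathcal E_j$, and $|\mathcal E_j|\leq3e^{h(b-i-i')l+E}$. Given this arc, there are at most $C\tau^3e^{h(i'+1)l+E}$ choices of $p_j$. For $p_j\in\mathcal Y$, exchange the roles of $i$ and $i'$.

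By Proposition \ref{p:decode}, the number of sequences is at most
$$C\tau^{8k}e^{3\tau}\exp\Big(k\big[h(b-i-i')l+E\big]+k\big[h(i+i'+2)l+2E\big]\Big).$$
Since $bl=\tau$ and $h\leq2$, this gives \eqref{e:broad}.
\end{proof}

\subsection{Proof of Theorem \ref{t:sep}}
Fix an integer $b\geq\max(4,C_0/\eta)$, and put $M=b^{2b^2}$ and $k=2M$. Choose $S_0$ so that Proposition \ref{p:matrix} applies with this $k$. Thus $S_0$ depends only on $\eta$.

\emph{Step 1: removing the weights.}
Write each $\gamma$ as a product $a_1\cdots a_M$, so that $a_1\cdots a_io$ is within bounded distance of the point of $[o,\gamma o]$ at distance $iL/M$ from $o$. The letters $a_i$ belong to
$$\mathcal A=\{a\in\Gamma:|d(o,ao)-L/M|\leq C\}.$$
Divide $\mathcal A$ into $O(L)$ classes according to $\lfloor\log\|\rho(a)\|\rfloor$. The \emph{type} of $\gamma$ is the sequence of classes $\mathcal A_1,\dots,\mathcal A_M$ of its letters. There are $O(L^M)$ types. By Lemma \ref{l:growth}, each $\gamma$ of a given type satisfies
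$$\|\rho(\gamma)\|^2\prod_i|\mathcal A_i|\leq C\Big(\sum_{a\in\mathcal A}\|\rho(a)\|^2\Big)^M\leq e^{(P_\rho+o(1))L}.$$
Let $\nu_0$ be the measure obtained by keeping one type and replacing each mass $\|\rho(\gamma)\|$ by 1. It suffices to prove
\begin{equation}
\label{e:type}
\|\nu_0\|_{e^{-\eta L}}\leq Ce^{C_0L/b}\prod_i|\mathcal A_i|^{1/2}.
\end{equation}

\emph{Step 2: choosing the block length.}
Proposition \ref{p:matrix} is efficient only if neighboring blocks branch at nearly the same constant rate. Let $h:[0,L]\to[0,2]$ be equal to $\frac ML\log|\mathcal A_i|$ on the $i$-th of $M$ equal intervals. For $0\leq j\leq b^2$, let $h_j$ be obtained by averaging $h$ over each of $b^{2j}$ equal intervals. The differences $h_{j+1}-h_j$ are orthogonal in $L^2$. Hence for some $j<b^2$,
\begin{equation}
\label{e:scale}
\int_0^L|h_{j+1}-h_j|\leq2L/b .
\end{equation}
Put $q=b^{2j+1}$, $\tau=L/q$, $l=\tau/b$ and $\delta=\tau^2e^{-\tau}$. Then $b\leq q\leq M$, so $\tau\leq L/b\leq\eta L$. Group the letters into $q$ blocks of equal length, $\gamma=w_1\cdots w_q$.

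\emph{Step 3: a product of matrices.}
We split $\nu_0$ into $O(e^{6\tau})$ parts. In each part, $w_1$ and $w_q$ are fixed, and $x=x_\gamma$ and $y=y_\gamma$ are fixed up to $e^{-\tau}$. In addition, each of $w_io$ and $w_i^{-1}o$ lies in a fixed arc of small constant length. The points $w_i^{-1}o$ and $w_{i+1}o$ subtend an angle at $o$ which is bounded below. So, if $W_i$ is the set of values of $w_i$ in one part, the sets $W_i^{-1}o$ and $W_{i+1}o$ are separated in angle.

By \eqref{e:firstvar}, with $n=n(x,\gamma y)$,
$$\nabla d(x,\pi_u(\gamma)y)=\Phi(x,\gamma y)+\big(\langle s_i(x),n\rangle-\langle s_i(y),\gamma^{-1}n\rangle\big)_i .$$
The last term is constant on each part up to $O(e^{-\tau})$. Put $z_0=x$, $z_q=\gamma y$, and $z_i=w_1\cdots w_io$ for $0<i<q$. Repeated use of Lemma \ref{l:four} gives
$$\Phi(x,\gamma y)=\sum_{i=1}^{q-1}\Phi(z_{i-1},z_{i+1})-\sum_{i=2}^{q-1}\Phi(z_{i-1},z_i)+O(\tau e^{-\tau}).$$
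By the invariance of $\Phi$ and the first claim of Lemma \ref{l:four}, on each part there are functions $f_i:W_i\to\RR^D$ such that
\begin{equation}
\label{e:model}
\nabla d(x,\pi_u(\gamma)y)=\sum_{i=2}^{q-2}\Phi(w_i^{-1}o,w_{i+1}o)+\sum_{i=2}^{q-1}f_i(w_i)+O(\tau e^{-\tau}).
\end{equation}

Let $\nu_1$ be the image of the counting measure on the whole product $W_2\times\dots\times W_{q-1}$ under the main term of \eqref{e:model}. Both $e^{-\eta L}$ and the error in \eqref{e:model} are $o(\delta)$. So the norm $\|\cdot\|_{e^{-\eta L}}$ of our part of $\nu_0$ is at most $C\|\nu_1\|_\delta$. Let $K_i$ be the matrix of Proposition \ref{p:matrix} for $\mathcal X=W_i^{-1}o$ and $\mathcal Y=W_{i+1}o$. Then $\hat\nu_1(-\xi)$ is the sum of the entries of a product of the $K_i$ and of diagonal unitary matrices. Since $|W_i|\leq Ce^\tau$ and $2k\geq4q$, H\"older's inequality gives
\begin{equation}
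\label{e:holder}
\|\nu_1\|_\delta\leq Ce^\tau\prod_{i=2}^{q-2}\big(\EE_\delta\|K_i\|^{2k}\big)^{1/2k}.
\end{equation}

\emph{Step 4: the branching numbers.}
Let $\bar h_i$ be the constant value of $h_j$ on $((i-1)\tau,i\tau)$. For $w\in W_{i+1}$ and $0\leq p\leq b$, let $w^{(p)}$ be the product of the letters making up the initial length $pl$ of $w$. The element $w^{(p)}$ and the arc of $\mathcal D_{pl}$ containing $wo$ determine each other up to $O(1)$ choices. Given $w^{(p)}$, there are at most $\exp\int_{i\tau+pl}^{i\tau+p'l}h_{j+1}$ choices of $w^{(p')}$. The same applies to $W_i^{-1}$, read backwards. Hence Proposition \ref{p:matrix} applies to $K_i$ with $\bar h_i$ in place of $h$ and with
$$E_i=\int_{(i-1)\tau}^{(i+1)\tau}|h_{j+1}-\bar h_i|+O(1).$$
We have $\bar h_{i+1}=\bar h_i$ unless $b$ divides $i$. So \eqref{e:scale} gives $\sum E_i\leq6L/b+O(1)$. Moreover,
$$\sum_i\bar h_i\tau\leq\sum_i\log|\mathcal A_i|,\qquad ql=L/b,\qquad q\tau/k\leq L/b .$$
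Inserting these bounds in \eqref{e:holder} and summing over the parts proves \eqref{e:type}. \qed

\section{Proof of the main theorems}
\label{s:proof}
We prove Theorem \ref{t:rep}. We may assume $\varepsilon<1$. Put $\eta=\varepsilon/100$, and take $S_0$ from Theorem \ref{t:sep}. It is enough to work in one chart $U$ and with representations of one dimension, since there are countably many of each. Fix a ball $\Omega\subset\HH$ which contains a fundamental domain for every $\pi_u(\Gamma)$, $u\in U$. In this section $L$ is a large integer and
$$\delta=e^{-\eta L},\qquad T_0=e^{\theta L},\qquad\Xi=e^{(P_\rho-1)L},$$
where $\theta>0$ is a rational multiple of $\eta$.

\subsection{Averages over small cubes}
Tile $\RR^D$ by cubes of side $T_0^{-1/2}$, and let $Q(u)$ be the cube containing $u$. The next lemma handles all representations at once.

\begin{lem}
\label{l:ae}
For each $L$, let $F(u,a,\rho)$ be a polynomial of degree $O(L)$ in the matrix entries of $\rho$ on a fixed symmetric generating set of $\Gamma$. Assume that its coefficients are bounded measurable functions of $u\in U$ and of a parameter $a$ in a measure space of mass at most one. Then for almost every $u$, all large $L$ and all $\rho$,
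$$\int|F(u,a,\rho)|^2\,da\leq L^C\sup_a\fint_{Q(u)}|F(\cdot,a,\rho)|^2 .$$
\end{lem}
\begin{proof}
For fixed $a$ and a cube $Q\subset U$, the coefficients span a subspace of $L^2(Q)$ of dimension at most $L^{C'}$. Let $e_i$ be its Gram--Schmidt basis for the normalized measure, and put $\Lambda(u,a)=\sum|e_i(u)|^2$. For almost every $(u,a)$ we have $|F(u,a,\rho)|^2\leq\Lambda(u,a)\fint_Q|F(\cdot,a,\rho)|^2$ for all $\rho$. The mean of $\int\Lambda\,da$ on each cube is at most $L^{C'}$. By Markov's inequality and the Borel--Cantelli lemma, $\int\Lambda(u,a)\,da\leq L^{C'+2}$ for almost every $u$ and all large $L$.
\end{proof}

We apply the lemma to countably many families $F$. Fix $u$ outside the exceptional sets and such that the corresponding surface is $S$-sparse. All gradients below are taken at this $u$, unless stated otherwise.

To bound $\fint_{Q(u)}|F|^2$, we majorize it by $\int\chi(v)|F(u+T_0^{-1/2}v)|^2dv$, where $\chi\in C_c^\infty(\RR^D)$ is non-negative and equals 1 on $[-1,1]^D$. Expanding the square gives $e^{O(L)}$ oscillatory integrals, with amplitudes of size $e^{O(L)}$. By Lemma \ref{l:deriv}, their phases $\varphi$ satisfy $|\partial_u^\alpha\varphi|\leq C_\alpha T_0L$. So, as functions of $v$, the phases are affine up to a term which is $O(L)$ with all its derivatives. Each derivative of an amplitude costs at most a power of $L$. By repeated integration by parts, the terms which do not satisfy
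\begin{equation}
\label{e:stationary}
|\nabla\varphi(u)|\leq T_0^{1/2}e^{\eta L}
\end{equation}
contribute $O(e^{-NL})$ in total, for every $N$.

\subsection{The upper bound}
Take $\theta=5\eta$, and let $T$ be an integer with $T_0\leq|T|\leq2T_0$. Every integer of large absolute value occurs for some $L$. For the test function \eqref{e:test}, the kernel in \eqref{e:selberg} is $\kappa(d)=e^{iTd}\kappa_0(d)$, where
$$\kappa_0(d)=-\frac1{2\pi}\int_0^\infty\frac{e^{iTt}(\psi'+iT\psi)(d+t-L)}{\sqrt{\sinh(d+t/2)\sinh(t/2)}}\,dt .$$
This vanishes for $d\geq L+1$. By integration by parts, it is $O(|T|^{-N})$ for every $N$ when $d\leq L-2$. For $|d-L|\leq3$, it is $O(T_0e^{-L/2})$ together with each of its derivatives.

Consider the matrix-valued function
$$\mathcal K_T(x,y)=\sum_{\gamma\in\Gamma}\kappa\big(d(x,\pi_u(\gamma)y)\big)\rho(\gamma),\qquad x,y\in\Omega .$$
The terms with $d(x,\gamma y)<L-\frac52$ are negligible. In the mean square of an entry of $\mathcal K_T(x,y)$ over $Q(u)$, condition \eqref{e:stationary} leaves only the pairs $\gamma,\gamma'$ whose distance functions have gradients within $\delta/2$. By \eqref{e:pairs} and Theorem \ref{t:sep}, this mean square is at most $CT_0^2e^{\eta L}\Xi$, uniformly in $x,y,T$. Lemma \ref{l:ae} with $a=(x,y,T)$ gives, for each of the $O(T_0)$ values of $T$,
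$$\|\mathcal K_T\|_{L^2(\Omega\times\Omega)}^2\leq CL^CT_0^3e^{\eta L}\Xi=CL^Ce^{16\eta L}\Xi .$$

Let $r=r_j$ with $|\Re r|$ large, and choose $T$ with $|\Re r-T|\leq\frac12$. Then $\Re\hat\psi(r-T)\geq1/C$, so \eqref{e:test} gives $|\hat f(r)|\geq e^{L\Im r}/C$. By \eqref{e:selberg}, $\hat f(r)$ is an eigenvalue of the operator with kernel $\mathcal K_T$ on a fundamental domain. Hence $e^{2L\Im r}\leq CL^Ce^{16\eta L}\Xi$. Letting $j\to\infty$, we get
$$G_\rho\leq\tfrac12(P_\rho-1)+8\eta .$$
This proves part (1).

\subsection{The lower bound}
\label{s:lower}
Assume $\tr\rho\geq0$, and choose $\theta$ with $30\eta\leq(1-\beta)\theta\leq33\eta$. The geometric sum in \eqref{e:trace} is
$$F(T)=\sum_{\gamma\in\mathcal G(X)}b_\gamma e^{iT\ell_\gamma},\qquad b_\gamma=\frac{\ell_\gamma^\#\psi(\ell_\gamma-L)\tr\rho(\gamma)}{2\sinh(\ell_\gamma/2)}\geq0 .$$
Represent each closed geodesic with $|\ell_\gamma-L|\leq2$ by an element whose axis meets $\Omega$. Then $b_\gamma\leq Cw_\gamma$ near $u$, where $w_\gamma=Le^{-L/2}\|\rho(\gamma)\|$. Let $\nu$ give the mass $w_\gamma$ to $\nabla\ell_\gamma$. By Theorem \ref{t:sep}, for large $L$,
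\begin{equation}
\label{e:nu}
\|\nu\|_\delta^2\leq e^{2\eta L}\Xi .
\end{equation}
Put $T_1=e^{-3\eta L}T_0$ and
$$d\mu(T)=\mathbf 1_{|T|\geq T_1}\Big(1-\frac{|T|}{T_0}\Big)_+\frac{dT}{T_0}.$$

\emph{The fourth moment.}
Let $T_1\leq|T|\leq T_0$. By \eqref{e:stationary}, \eqref{e:quads} with $\lambda=1$, and \eqref{e:nu}, we have $\fint_{Q(u)}|F(T)|^4\leq Ce^{4\eta L}\Xi^2$. Lemma \ref{l:ae}, applied to $F^2$, gives
\begin{equation}
\label{e:fourth}
\int|F|^4d\mu\leq e^{5\eta L}\Xi^2 .
\end{equation}

\emph{The second moment.}
On each cube, call a pair $\gamma,\gamma'$ \emph{near} if $|\nabla\ell_\gamma-\nabla\ell_{\gamma'}|\leq\delta/4$ at the center of the cube, and \emph{far} otherwise. The gradients vary by $O(LT_0^{-1/2})=o(\delta)$ on $Q(u)$. So at $u$ the difference is at most $\delta/2$ for near pairs, and at least $\delta/8$ for far pairs. Expanding the square, write
$$\int|F|^2d\mu=\mathcal I_{\rm near}+\mathcal I_{\rm far}.$$

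If the range $|T|<T_1$ were included, each near pair would contribute a non-negative amount, because $(1-|t|)_+$ has non-negative Fourier transform. We keep the diagonal and bound the contribution of $|T|<T_1$ by \eqref{e:pairs} and \eqref{e:nu}. This gives
\begin{equation}
\label{e:near}
\mathcal I_{\rm near}\geq\sum_\gamma b_\gamma^2-Ce^{-\eta L}\Xi .
\end{equation}

Next expand $\fint_{Q(u)}|\mathcal I_{\rm far}|^2$. It involves two frequencies $T,T'$ and two far pairs, with gradient differences $p,p'$. By symmetry we may assume $|T'|\geq|T|$. Condition \eqref{e:stationary} reads
\begin{equation}
\label{e:resonant}
|Tp-T'p'|\leq T_0^{1/2}e^{\eta L}.
\end{equation}
It implies $|p-\lambda p'|\leq\delta/4$, where $\lambda=T'/T$ and $1\leq|\lambda|\leq e^{3\eta L}$. Since $|p'|\leq CL$, we then have $|p-\lambda'p'|\leq\delta/2$ for some $\lambda'$ in a fixed set of $CLe^{4\eta L}$ numbers with $|\lambda'|\geq1$. By \eqref{e:quads} and \eqref{e:nu}, the quadruples which satisfy \eqref{e:resonant} for some $T,T'$ have total weight at most $CLe^{8\eta L}\Xi^2$.

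For such a quadruple and a given $T$, the bound $|p'|\geq\delta/8$ confines $T'$ to an interval of length $16T_0^{1/2}e^{2\eta L}$. Hence
$$\fint_{Q(u)}|\mathcal I_{\rm far}|^2\leq CLe^{10\eta L}T_0^{-1/2}\Xi^2\leq CLe^{-5\eta L}\Xi^2 .$$
As a quadratic form in the traces, $\mathcal I_{\rm far}$ is a polynomial in $\rho$ of degree $O(L)$. So Lemma \ref{l:ae} gives $|\mathcal I_{\rm far}|\leq e^{-\eta L}\Xi$ at $u$. Together with \eqref{e:near} and \eqref{e:diag}, this shows that along the sequence of Lemma \ref{l:growth},
\begin{equation}
\label{e:second}
\int|F|^2d\mu\geq e^{-o(L)}\Xi .
\end{equation}

\emph{Counting eigenvalues.}
By \eqref{e:fourth}, \eqref{e:second} and the Cauchy--Schwarz inequality, the set
$$\mathcal T=\{T:\ |T|\leq T_0,\ |F(T)|^2\geq e^{-\eta L}\Xi\}$$
has Lebesgue measure at least $e^{-6\eta L}T_0$.

Let $A$ be as in part (2), so that $0<A<\frac12(P_\rho-1)-3\theta$. Suppose that $|T|\leq T_0$ and that no $r_j$ with $\Im r_j\geq A$ has $\Re r_j$ within $e^{\eta L}$ of $\pm T$. The function $\hat\psi$ decays rapidly in horizontal strips. So \eqref{e:trace}, \eqref{e:test} and the bound $N_0(R)=O(R^2)$ give
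$$|F(T)|\leq CT_0^2e^{AL}\leq Ce^{-\theta L}\Xi^{1/2}.$$
Thus $T\notin\mathcal T$ when $L$ is large. Each $r_j$ accounts for a set of $T$ of measure at most $4e^{\eta L}$, and therefore
$$N_A(2T_0)\geq e^{-8\eta L}T_0=T_0^{1-8\eta/\theta}.$$
We have $1-8\eta/\theta>\beta$, and the ratios of consecutive admissible values of $L$ tend to one. Hence $N_A(R)\geq R^\beta$ for all large $R$. Letting $\beta\to0$ gives the lower bound for $G_\rho$, which is trivial when $\frac12(P_\rho-1)\leq\varepsilon$.

This proves Theorem \ref{t:rep}. Taking $\rho(\gamma)=e^{\int_\gamma\omega}$ and using Section \ref{s:sparse} gives Theorems \ref{t:gap} and \ref{t:count}. \qed

\section{Small forms and the failure of quantum unique ergodicity}
\label{s:nonque}

\subsection{Proof of Corollary \ref{c:nonque}}
The principal eigenvalue of $-\Delta_\omega$ has a positive eigenfunction $\phi_0$, and it corresponds to $r_0=i(\Press(\omega)-\frac12)$, see \cite[\S2]{GJ}. Divide the eigenvalue equation by $\phi_0$ and integrate over $X$. Since $\omega$ is coclosed, the term $\langle\omega,d\log\phi_0\rangle$ integrates to zero, and
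$$\Press(\omega)(\Press(\omega)-1)\Vol(X)=\int_X|d\log\phi_0|^2+\int_X|\omega|^2 .$$
Apply this to $2\omega$. If $\int_X|\omega|^2\geq c\Vol(X)$, we obtain
$$\tfrac12(\Press(2\omega)-1)\geq\tfrac14\big(\sqrt{1+16c}-1\big).$$
Theorem \ref{t:gap}, with $\varepsilon$ smaller than the right-hand side, gives $G_\omega>0$. By \cite[Proposition 4.1]{GJ}, which follows an observation of Anantharaman \cite{An}, the eigenfunctions of $\Delta_\omega$ then have at least two different semiclassical measures. \qed

\subsection{Discussion on the remaining error}
The genus enters through Proposition \ref{p:decode}. As $\varepsilon$ decreases we need higher moments in Proposition \ref{p:matrix}, hence more rays, and hence enough deformations to tell these rays apart.

A count of parameters suggests that our method cannot remove $\varepsilon$ in a fixed genus. At frequency $T$, Teichm\"uller space provides roughly $T^{6g-6}$ essentially different surfaces. This can separate $e^{cL}$ geodesics only while $L$ is at most a multiple of $g\log T$. On a given surface, Theorem \ref{t:gap} thus does not decide whether $G_\omega>0$ when $0<\Press(2\omega)-1\leq2\varepsilon$. Its upper bound does suggest that, for generic surfaces, \eqref{e:conj} should be an equality.

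\begin{thebibliography}{BBK}

\bibitem[An]{An} N. Anantharaman, \emph{Spectral deviations for the damped wave equation}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[BBK]{BBK} F. Benaych-Georges, C. Bordenave and A. Knowles, \emph{Spectral radii of sparse random matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56} (2020).

\bibitem[BC]{BC} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. \textbf{190} (2019).

\bibitem[BG]{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[CD]{CD} A. Cohen and S. Dyatlov, \emph{A $1/64$ spectral gap for surfaces with $\delta=1/2$}, arXiv:2609.30261.

\bibitem[GM]{GM} W. Goldman and G. Margulis, \emph{Flat Lorentz 3-manifolds and cocompact Fuchsian groups}, Contemp. Math. \textbf{262} (2000).

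\bibitem[Go]{Go} Y. Gong, \emph{Spectral distribution of twisted Laplacian on typical hyperbolic surfaces of high genus}, arXiv:2306.16121.

\bibitem[GJ]{GJ} Y. Gong and L. Jin, \emph{Sublinear lower bounds of eigenvalues for twisted Laplacian on compact hyperbolic surfaces}, arXiv preprint, April 2025.

\bibitem[IV]{IV} M. Ingremeau and M. Vogel, \emph{Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature}, arXiv:2403.13739.

\bibitem[JN]{JN} D. Jakobson and F. Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[Mi]{Mi} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. \textbf{94} (2013).

\bibitem[MT]{MT} L. Monk and J. Thomas, \emph{The tangle-free hypothesis on random hyperbolic surfaces}, Int. Math. Res. Not. (2022); arXiv:2008.09363.

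\bibitem[Mo1]{Mo1} J. Moy, \emph{Spectral gap for Pollicott--Ruelle resonances on random coverings of Anosov surfaces}, arXiv:2602.03726.

\bibitem[Mo2]{Mo2} J. Moy, \emph{Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09869.

\bibitem[M\"u]{Mu} W. M\"uller, \emph{A Selberg trace formula for non-unitary twists}, Int. Math. Res. Not. (2011).

\bibitem[Na]{Na} F. Naud, \emph{On the rate of mixing of circle extensions of Anosov maps}, J. Spectr. Theory \textbf{9} (2019).

\bibitem[NS]{NS} F. Naud and P. Spilioti, \emph{On the spectrum of twisted Laplacians and the Teichm\"uller representation}, arXiv preprint, 2022.

\bibitem[Ru]{Ru} Z. Rudnick, \emph{GOE statistics on the moduli space of surfaces of large genus}, Geom. Funct. Anal. \textbf{33} (2023).

\bibitem[Sj]{Sj} J. Sj\"ostrand, \emph{Asymptotic distribution of eigenfrequencies for damped wave equations}, Publ. Res. Inst. Math. Sci. \textbf{36} (2000).

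\bibitem[So]{So} L. Soares, \emph{Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay}, arXiv:2610.17276.

\bibitem[We]{We} A. Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. \textbf{80} (1964).

\end{thebibliography}
\end{document}
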